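\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\case#1#2{\par\addvspace{\medskipamount}%
    \noindent \underline{\emph{Case #1. #2\,}}\par\smallskip}

\let\epsilon\varepsilon
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\qi{\mathbf i}
\def\qj{\mathbf j}
\def\CS{\mathrm{CS}}
\def\SU{\mathrm{SU}}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Unknotting number, genus and braid index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee and Lee proved that the unknotting number of a 3-braid knot is at most its genus.
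We determine what this inequality becomes for an arbitrary braid index.
Up to universal multiplicative constants, the largest unknotting number of a knot
with genus at most $g$ and braid index at most $b$ is $b(g+b)$.
This order is attained by strongly quasipositive knots when $g\ge b$,
and by genus one knots when $g<b$.
The lower bound comes from an obstruction to unknotting which uses
$\SU(2)$ representations with small meridional holonomy.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For a knot $K$ in $S^3$, we write $u(K)$, $g(K)$, $g^*(K)$ and $b(K)$ for its
\emph{unknotting number}, \emph{genus}, smooth \emph{4-genus} and \emph{braid index}.
Lee and Lee~\cite{LL13} proved that
$$
u(K)\le g(K)\quad\mbox{if } b(K)\le 3,
$$
and pointed out that some 4-braid knots violate this inequality.
The violations in their table are by one.
The largest ratio $u/g$ that we have found in the literature, for any braid index,
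is $3$. It is attained by the knot $9_{35}$~\cite{Owe08}.

This paper determines how large the unknotting number can be
when the genus and the braid index are given. Put
$$
U(g,b)=\max\{\,u(K)\mid g(K)\le g,\ b(K)\le b\,\}.
$$

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all $g\ge 1$ and $b\ge 2$,
$$c\,b(g+b)\le U(g,b)\le 2b(g+b).$$
\end{theorem}

The upper bound is a consequence of a theorem of Ito~\cite{Ito22}.
He showed that a knot of genus $g$ and braid index $b$ has crossing number at most
$f(b)(2g-1+b)$, where $f(2)=1$, $f(3)=5/3$ and $f(b)=2b-5$ for $b\ge4$.
The unknotting number is at most half the crossing number.
Our contribution is the lower bound, which says that this estimate loses only
a constant factor, for every $g$ and $b$.

Let $R_b=\limsup_{g\to\infty}U(g,b)/g$.
By~\cite{LL13}, $R_2=R_3=1$. For larger $b$ we obtain linear growth.

\begin{corollary}\label{cor:ratio}
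For every $b\ge 4$, we have $cb\le R_b\le 2b-5$.
\end{corollary}

The knots which give the lower bound are explicit.
Let $\sigma_k$ be the Artin generators of the braid group, and let
$a_{lk}=\sigma_{l-1}\cdots\sigma_{k+1}\sigma_k\sigma_{k+1}^{-1}\cdots\sigma_{l-1}^{-1}$,
$k<l$, be the band generators~\cite{BKL98}.
Closures of positive words in the $a_{lk}$ are called \emph{strongly quasipositive}.
For $p,N\ge1$, let $K_{p,N}$ be the closure of the $3p$-braid
$$
(a_{p+1,1}\,a_{p+2,2}\cdots a_{3p,2p})^{3N}\,\sigma_{3p-1}\cdots\sigma_2\sigma_1 .
$$
For $p=1$ this is the torus knot $T(3,3N+1)$.

\begin{theorem}\label{thm:families}
There are a constant $c_0>0$ and an integer $C\ge 3$ such that the following hold
for all $p\ge2$ and $N\ge 1$.
\begin{enumerate}
\item[(i)] $K_{p,N}$ is a strongly quasipositive knot with
$$b(K_{p,N})\le 3p,\qquad g^*(K_{p,N})=g(K_{p,N})=3pN,\qquad u(K_{p,N})\ge c_0\,p^2N.$$
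\item[(ii)] There is a genus one knot $L_p$ with $b(L_p)\le Cp$ and $u(L_p)\ge c_0\,p^2$.
\end{enumerate}
\end{theorem}

Strongly quasipositive 3-braid knots satisfy $g^*=u=g$~\cite{LL13}.
By (i), the second equality fails for larger braid index by as much as
Corollary~\ref{cor:ratio} permits.
Since our braid contains the factor $\sigma_{3p-1}\cdots\sigma_1$,
the knot $K_{p,N}$ is also fibered~\cite{Ban22}.
It belongs to the class of $\mathcal T$-positive knots, in which Bode and Tru\"ol
found an example with $g=2$ and $u\ge3$~\cite[Example 6.1]{BT26}.
Whether $u$ is bounded on genus one knots is asked in~\cite{Ito24};
part (ii) gives the exact order of its growth in the braid index.

\medskip

Several familiar lower bounds for $u$ cannot prove Theorem~\ref{thm:families}.
Those given by signatures, by $\tau$, $s$ and $\Upsilon$, and by the number of generators of
the Alexander module are all at most $2g$; see~\cite{FP22} for a discussion of this barrier.
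We use the following criterion instead.
We regard $\SU(2)$ as the group of unit quaternions and $\C$ as $\R+\R\qi$.
Let $\Delta_K$ be the Alexander polynomial of $K$, and let $m$ and $\ell$ be a meridian and a
preferred longitude, with any fixed orientations.

\begin{theorem}\label{thm:criterion}
Let $K$ be a knot, $0<\alpha_0<\alpha_1<\pi/2$ and $\eta>0$. Assume the following.
\begin{enumerate}
\item[(i)] The function $\Delta_K(e^{2\qi\theta})$ has exactly one zero with
$0<\theta\le\alpha_1$. This zero is simple and smaller than $\alpha_0$.
\item[(ii)] If $\rho:\pi_1(S^3\setminus K)\to\SU(2)$ is nonabelian,
$\rho(m)=e^{\qi\theta}$, $\rho(\ell)=e^{\qi\lambda}$, and $\theta=\alpha\cos\lambda$
for some $\alpha\in[\alpha_0,\alpha_1]$, then $\sin\lambda\le-\eta$.
\end{enumerate}
Then
$$u(K)\ge \frac{\eta\,(\alpha_1-\alpha_0)}{4\alpha_1^2}.$$
\end{theorem}

The closest earlier work is that of Daemi and Scaduto~\cite{DS24},
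who bounded the unknotting number by the Chern--Simons filtration of singular instanton homology.
They use traceless representations, and for sums of genus one two-bridge knots
their bound stays below $2g$.
Imori, Park and Taniguchi~\cite{IPT26} used this filtration to restrict the signs in an
unknotting sequence.
The strength of Theorem~\ref{thm:criterion} comes from its denominator, as the holonomy tends to zero.

Our constant $c$ is not made explicit, and so Corollary~\ref{cor:ratio} does not locate
the first braid index at which $R_b$ exceeds one.

\medskip\noindent
\textbf{Question.}\ \ Is $R_4>1$? Does $R_b/b$ converge as $b\to\infty$?

\medskip
Lee and Lee also asked whether the unknotting number equals the genus for a connected sum
of a positive and a negative 2-braid knot.
Brittenham and Hermiller~\cite{BH25} showed that it does not in general.
We do not settle the remaining cases of that question.

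\medskip
Here is an outline of the proofs.
We tie $K$ into an essential circle of the 3-torus, and add to the Chern--Simons functional
$\alpha$ times a function of the holonomy along the resulting loop.
Floer homology selects one critical value of this functional.
Critical points carry a flux of size at most $\alpha$ along the loop,
so passing the loop through itself changes the selected value by at most $\alpha^2$.
On the other hand, once $\alpha$ has passed a root of $\Delta_K$, the abelian critical
points have the wrong degree to be selected, and the value moves at speed at least $\eta$.
This proves Theorem~\ref{thm:criterion}.
For $K_{p,N}$ the first root occurs at an angle of order $1/(p^2N)$, and
the nearby representations are controlled by the isoperimetric inequality for triangles.

Several ingredients are borrowed.
The selected value is an analogue of the spectral invariants of symplectic topology,
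which give lower bounds for Hofer's distance~\cite{Vit92,Sch00};
for such invariants in gauge theory see~\cite{Dae20,DS24}.
Perturbations along a solid torus go back to Floer~\cite{BD95}, and were applied to knot groups
in~\cite{KM04,Zen18}.
Our use of the 3-torus follows~\cite{KM10}, the jump of degree at a root of $\Delta_K$ is a version
of a result of Herald~\cite{Her97}, and the integral in Lemma~\ref{lem:cross} is modelled on
the crossing number of a divergence-free field~\cite{FH91}.

\section{Instanton homology of the 3-torus}

We identify $\mathfrak{su}(2)$ with the Euclidean space $\R^3$ of imaginary quaternions,
so that $[X,Y]=2X\times Y$.

Let $T^3$ be the product of three circles.
Take a $U(2)$-bundle over $T^3$ whose first Chern class is dual to the third circle.
Fix a connection on its determinant which is trivial outside a thin neighborhood of that circle.
All connections $A$ are required to induce this one, and $F_A$ denotes the traceless part of
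the curvature. We call $A$ \emph{flat} if $F_A=0$.
Gauge transformations have determinant one.
A flat connection is given by a triple $(x,y,z)$ in $\SU(2)$ such that $xy=-yx$ and $z$ commutes with
$x$ and $y$. Up to conjugation there are two such triples, namely $(\qi,\qj,\pm1)$.

Let $\Sigma$ be a torus parallel to the first two circles.
Let $\gamma$ be a parallel copy of the first circle, with a solid torus neighborhood $V$
which misses $\Sigma$ and the thin neighborhood above.
Over $V$, our connections are $\SU(2)$-connections.

Let $\tilde{\mathcal B}$ be the space of connections modulo the identity component of the gauge group.
The Chern--Simons functional $\CS:\tilde{\mathcal B}\to\R$ is normalized by
$d\CS_A(a)=\pm\int\langle F_A\wedge a\rangle$. The sign is fixed in Lemma~\ref{lem:BD}.

\begin{definition}[admissible perturbation and degree]
Let $\mathcal P$ be a Banach space of holonomy perturbations as in~\cite[\S3.2]{KM11}.
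Its elements are bounded gauge invariant functions of $A$.
It is built from countably many cylinder functions, among which we include all those used below.

The bundle has odd degree on $\Sigma$. Hence there is $\epsilon_0>0$ such that every
reducible connection has $\sup_\Sigma|F_A|\ge\epsilon_0$.
We call $h\in\mathcal P$ \emph{admissible} if $\sup_A\sup_\Sigma|\operatorname{grad}h(A)|<\epsilon_0$.
This is an open and convex condition. It implies that all critical points of $\CS+h$ are irreducible.

The \emph{degree} of a nondegenerate critical point of $\CS+h$ in $\tilde{\mathcal B}$
is its Floer grading in $\Z$, defined by the spectral flow of the Hessian from a fixed flat connection.
Gauge transformations change it by multiples of $8$.
\end{definition}

We recall the following facts from~\cite[Chapter 5]{Don02}, \cite[\S3]{KM11} and~\cite{BD95}.
For perturbations which are not small, see also~\cite[\S4]{LPZ23}.

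\begin{theorem}[Floer]\label{thm:floer}
The following hold for admissible perturbations.
\begin{enumerate}
\item[(i)] If $h_n\to h$ and $A_n$ is a critical point of $\CS+h_n$, then a subsequence of $A_n$ converges
modulo gauge to a critical point of $\CS+h$.
\item[(ii)] For a dense set of $h$, called \emph{regular}, the critical points of $\CS+h$ in
$\tilde{\mathcal B}$ are nondegenerate and generate a chain complex $C_*(h)$ over $\Z/2$,
which is finite dimensional in each degree.
\item[(iii)] For regular $h$ and $h'$, there is a chain map $C_*(h)\to C_*(h')$ which preserves degree and induces an
isomorphism on homology. Up to an arbitrarily small further perturbation, it counts downward gradient
trajectories of $\CS+h+\beta(t)(h'-h)$, where $\beta$ increases from $0$ to $1$.
\item[(iv)] The two flat connections are nondegenerate, and their degrees differ by $4$ modulo $8$.
In particular, $H_0(C_*(h))=\Z/2$.
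\end{enumerate}
\end{theorem}

\begin{definition}[spectral value]
For regular $h$, the \emph{level} of a chain is the largest value of $\CS+h$ at a critical point
occurring in it. The \emph{spectral value} $\spec(h)$ is the least level of a cycle
representing the nonzero element of $H_0(C_*(h))$.
\end{definition}

Along a trajectory in (iii), the functional increases by at most $\sup|h'-h|$. Therefore
$$|\spec(h')-\spec(h)|\le\sup|h'-h|,$$
and $\spec$ extends continuously to all admissible perturbations.
If all critical points of $\CS+h$ are nondegenerate, then $\spec(h)$ is the value of $\CS+h$ at
a critical point of degree $0$. This follows from (i) and the implicit function theorem,
by approximating $h$ with regular perturbations.

\begin{lemma}\label{lem:mean}
Let $h$ and $h+k$ be admissible, and let $I\subset\R$ be a closed interval.
Suppose that, for $0\le t\le1$, each critical point $A$ of $\CS+h+tk$
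either satisfies $k(A)\in I$ or is nondegenerate of degree $\not\equiv0\bmod 4$. Then
$$\spec(h+k)-\spec(h)\in I.$$
\end{lemma}

\begin{proof}
Let $I'$ be an open interval containing $I$.
We claim that if $e\in\mathcal P$ is small enough, then $k(A)\in I'$ for every $t$ and every nondegenerate critical point
$A$ of $\CS+h+tk+e$ of degree $0$.
Otherwise, by Theorem~\ref{thm:floer}(i), counterexamples with $e\to0$ converge modulo gauge to
a critical point $A$ of some $\CS+h+tk$ with $k(A)\notin I$.
Then $A$ is nondegenerate of degree $\not\equiv0\bmod4$, and so are the counterexamples near it.
This is a contradiction.

The gradients of elements of $\mathcal P$ are dense in the tangent space at each irreducible
connection~\cite[\S3]{KM11}.
By the Sard--Smale theorem, we can therefore take $e$ arbitrarily small and such that the pairs $(t,[A])$,
with $A$ critical for $\CS+h+tk+e$, form a compact 1-manifold.
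By Sard's theorem, for almost every $t$ all critical points are nondegenerate.
Near such a $t$, those of degree $0$ form finitely many smooth paths,
and the critical value along each path has derivative $k(A)\in I'$.

The function $f(t)=\spec(h+tk+e)$ is Lipschitz, and at each nearby parameter it equals one of
these critical values.
Hence $f'(t)\in I'$ for almost every $t$, and so $f(1)-f(0)\in I'$.
Now let $e\to0$ and shrink $I'$ to $I$.
\end{proof}

\begin{definition}[perturbation along a tube]
Fix a nonnegative 2-form $\nu$ of integral one with compact support in the interior of $D^2$.
A \emph{tube} is an orientation preserving immersion $q:S^1\times D^2\to V$.
Let $H_A(s,w)$ be the holonomy of $A$ around the loop $q(\,\cdot\,,w)$, based at $q(s,w)$. Define the cylinder function
$$h_q(A)=-\int_{D^2}(\re H_A)\,\nu .$$
\end{definition}

The function $h_q$ depends only on $A|_V$, so all linear combinations of such functions are admissible.
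The first variation of holonomy gives
$dh_q(a)=\pm\int\langle\im H_A,q^*a\rangle\wedge\nu$. Hence the critical points of $\CS+\alpha h_q$ are the solutions of
\begin{equation}\label{eq:crit}
F_A=\pm\alpha\,q_*\bigl((\im H_A)\,\nu\bigr),
\end{equation}
where $q_*$ sums over preimages. Likewise, for a smooth family of tubes $q_t$ and a fixed smooth $A$,
\begin{equation}\label{eq:move}
\frac{d}{dt}h_{q_t}(A)=\pm\int_{S^1\times D^2}
\bigl\langle \im H_A,\,F_A(\partial_tq\wedge\partial_sq)\bigr\rangle\,ds\,\nu .
\end{equation}

\begin{lemma}[\cite{BD95,Her94,HK18}]\label{lem:BD}
Let $q$ be an embedding. For a suitable choice of the sign of $\CS$, independent of $q$,
the critical points of $\CS+\alpha h_q$ correspond, by restriction and modulo gauge, to the flat connections outside the tube
whose holonomies $M$ and $L$ along its meridian and longitude satisfy
$$M=\exp(\alpha\im L).$$
At such a point $h_q=-\re L$.
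If $L\ne\pm1$, then the kernel of the Hessian, modulo gauge, is the space of first order deformations
of the flat connection, modulo gauge, which satisfy this equation to first order.
\end{lemma}

\section{Proof of Theorem~\ref{thm:criterion}}

Tie $K$ into $\gamma$ inside a small ball in $V$.
Let $q_K$ be an embedded tube with this core, framed by the product framing of $\gamma$ and the
Seifert framing of $K$. Write $h_K=h_{q_K}$, and put
$$S_K(\alpha)=\spec(\alpha h_K)-\spec(0),\qquad 0<\alpha<\pi/2 .$$
In the next three lemmas, $m$ and $\ell$ are oriented as the meridian and longitude of the tube.

\begin{lemma}\label{lem:reps}
Modulo gauge, the critical points of $\CS+\alpha h_K$ correspond two-to-one to the representations
$\rho:\pi_1(S^3\setminus K)\to\SU(2)$ such that
$$\rho(m)=e^{\qi\theta},\qquad\rho(\ell)=e^{\qi\lambda},\qquad\theta=\alpha\cos\lambda .$$
At such a point $h_K=\sin\lambda$.
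\end{lemma}

\begin{proof}
A flat connection outside $\gamma$ is a triple $(x,y,z)$ with $xy=-yx$ and $xz=zx$.
Its meridional holonomy $M$ is the commutator of $y$ and $z$.
We use up the conjugation by setting $x=\qi$ and $y=\qj$.
Then $z=e^{\qi\phi}$ and $M=e^{\pm2\qi\phi}$, so each value $M=e^{\qi\theta}$ comes from two values of $z$.

A flat connection outside $q_K$ consists of such a triple and a representation $\rho$
with $\rho(m)=M$. Its longitudinal holonomy is $L=\qi\rho(\ell)$.
Suppose that $M=\exp(\alpha\im L)$. Then $M\ne-1$.
Also $M\neq 1$, since otherwise $\rho$ is trivial and $L=\qi$.
Thus $\rho(\ell)$, which commutes with $M$, has the form $e^{\qi\lambda}$.
Now $\im L=(\cos\lambda)\qi$ and $-\re L=\sin\lambda$, and Lemma~\ref{lem:BD} applies.
\end{proof}

\begin{lemma}\label{lem:cross}
$|S_K(\alpha)|\le 2\alpha^2u(K)$.
\end{lemma}

\begin{proof}
For a tube $q$ and a bivector $\xi$ at a point $v\in V$, put
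$$|\xi|_q=\sum_{q(z)=v}\bigl|\nu\bigl((dq_z)^{-1}\xi\bigr)\bigr| .$$
For a smooth family of tubes $q_t$, $0\le t\le 1$, we claim that
\begin{equation}\label{eq:length}
|\spec(\alpha h_{q_1})-\spec(\alpha h_{q_0})|\le\alpha^2\int_0^1\!\!\int_{S^1\times D^2}
|\partial_tq\wedge\partial_sq|_{q_t}\,ds\,\nu\,dt .
\end{equation}

Subdivide $[0,1]$ at rational points, and let $[t',t'']$ be one of the subintervals.
Put $h=\alpha h_{q_{t'}}$ and $k=\alpha h_{q_{t''}}-h$.
Let $A$ be a critical point of $\CS+h+\tau k$ for some $\tau\in[0,1]$.
Its curvature is a convex combination of two terms as in~\eqref{eq:crit}. Since $|\im H_A|\le1$,
$$|F_A(\xi)|\le\alpha\max\bigl(|\xi|_{q_{t'}},|\xi|_{q_{t''}}\bigr).$$
The quantity $|\xi|_{q_t}$ is continuous in $(t,\xi)$, because $\nu$ vanishes near $\partial D^2$.
So~\eqref{eq:move} gives
$$|k(A)|\le\alpha^2\int_{t'}^{t''}\!\!\int_{S^1\times D^2}
\bigl(|\partial_tq\wedge\partial_sq|_{q_t}+o(1)\bigr)\,ds\,\nu\,dt,$$
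where $o(1)$ tends to zero uniformly with the mesh of the subdivision.
By Lemma~\ref{lem:mean}, the same bound holds for $|\spec(h+k)-\spec(h)|$.
Summing over the subintervals and refining the subdivision, we obtain~\eqref{eq:length}.

Consider the integrand of~\eqref{eq:length} at a point $z\in S^1\times D^2$.
The preimage $z$ itself contributes nothing, because $\nu(\partial_s,\cdot\,)=0$.
Hence the integral vanishes for an isotopy of embedded tubes.

Now consider a crossing change.
After an isotopy, the two strands involved are straight product tubes in perpendicular directions.
Keep the second fixed, and translate the first through it.
The integrand vanishes on the second strand, where $\partial_tq=0$.
Each line $w=\mathrm{const}$ of the first strand sweeps once across a meridian disk of the second,
and so contributes $\int\nu=1$.
Hence the integral in~\eqref{eq:length} equals $1$.

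A crossing change alters the framing by $\pm2$ relative to the Seifert framing.
One more crossing change, at a small kink, restores it without changing the knot type.
Thus $2u(K)$ crossing changes and some isotopies take $q_K$ to $q_O$, where $O$ is the unknot.
This gives $|S_K(\alpha)-S_O(\alpha)|\le2\alpha^2u(K)$.
Finally, $h_O$ vanishes at the flat connections and, by Lemma~\ref{lem:reps}, at all critical points of
$\CS+\alpha'h_O$ for $0<\alpha'\le\alpha$. So $S_O(\alpha)=0$ by Lemma~\ref{lem:mean}.
\end{proof}

The only abelian representation in Lemma~\ref{lem:reps} has $\lambda=0$ and $\theta=\alpha$.
It gives two smooth paths of critical points, which start at the two flat connections when $\alpha=0$.
Let $A_\alpha$ be either of these paths.

\begin{lemma}\label{lem:jump}
The critical point $A_\alpha$ is nondegenerate if $\Delta_K(e^{2\qi\alpha})\ne0$.
When $\alpha$ passes a simple zero of $\Delta_K(e^{2\qi\alpha})$, its degree changes by $\pm2$.
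\end{lemma}

\begin{proof}
Let $E\subset V$ be the small ball minus the tube; it is a copy of the exterior of $K$.
Put $\omega=e^{2\qi\alpha}\ne1$.
Over $E$, the adjoint local system is $\R\qi\oplus\C_\omega\qj$,
where $m$ acts on $\C_\omega=\C$ by multiplication by $\omega$.

Linearize the description in the proof of Lemma~\ref{lem:reps}.
Since $\lambda=0$, the equation $\theta=\alpha\cos\lambda$ fixes $\theta$, and hence $z$, to first order.
So a deformation is a cocycle of $\pi_1(E)$ which vanishes on $m$.
Such a cocycle also vanishes on $\ell$.
Its $\R\qi$ part is zero, and each class in $H^1(E;\C_\omega)$ contains exactly one such cocycle.
By Lemma~\ref{lem:BD}, the kernel of the Hessian is therefore $H^1(E;\C_\omega)$.
It vanishes if $\Delta_K(\omega)\ne0$, and it is a complex line if $\omega$ is a simple root.

Suppose that $\omega$ is a simple root.
The change of degree is, up to sign, the signature of the derivative in $\alpha$ of the Hessian on its kernel,
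provided that this form is nondegenerate.
The Hessians vanish on gauge directions for all $\alpha$, so the form may be computed on any
representatives of the kernel.

Choose a gauge over $E$ in which $A_\alpha$ acts on $\C$-valued forms by $d_\alpha=d+2\qi\alpha\varphi\wedge{}$,
where the closed 1-form $\varphi$ represents a generator of $H^1(E;\Z)$.
Since $H^*(\partial E;\C_\omega)=0$, the kernel is spanned over $\C$ by a $d_\alpha$-closed 1-form $a$
supported in the interior of $E$.
This form vanishes on the tube, so only $\CS$ contributes to the Hessian, which is
$\pm\re\int_E d_\alpha a\wedge\bar a$. Its derivative in $\alpha$ is
$$\Gamma(a)=\pm2\qi\int_E\varphi\wedge a\wedge\bar a .$$
As $\Gamma(za)=|z|^2\Gamma(a)$ for $z\in\C$, it remains to show that $\Gamma(a)\ne0$.

If $\Gamma(a)=0$, then Poincar\'e duality gives $\varphi\wedge a=d_\alpha a'$ for some $a'$.
Then $a-2\qi\tau a'$ is $d_{\alpha+\tau}$-closed modulo $\tau^2$.
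So a nonzero null vector of a square Alexander matrix at $t=\omega$ extends to a null vector
modulo $(t-\omega)^2$. Hence $(t-\omega)^2$ divides $\Delta_K(t)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $\alpha\in[\alpha_0,\alpha_1]$.
By hypothesis (i), Theorem~\ref{thm:floer}(iv) and Lemma~\ref{lem:jump},
the two critical points of $\CS+\alpha h_K$ which come from the abelian representation are nondegenerate
of degree $2\bmod4$.
By hypothesis (ii) and Lemma~\ref{lem:reps}, all the others have $\pm h_K\ge\eta$,
with a sign depending only on the chosen orientations of $m$ and $\ell$.
Lemmas~\ref{lem:mean} and~\ref{lem:cross} now give
$$\eta(\alpha_1-\alpha_0)\le|S_K(\alpha_1)-S_K(\alpha_0)|\le4\alpha_1^2\,u(K).$$
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:families}}

In this section, the constants implied by $O(\cdot)$ are absolute.
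In particular, they do not depend on $p$, on $N$ or on the representation.
We first put Theorem~\ref{thm:criterion} in a form that fits both of our families.

\begin{lemma}\label{lem:scale}
Consider a family of knots $K$, each with an integer $p$ and a number $0<\epsilon\le1/p$.
Let $\kappa>0$ be fixed. Suppose that the following hold when $p$ is large.
\begin{enumerate}
\item[(a)] The function $\Delta_K(e^{2\qi s\epsilon})$ has exactly one zero with $0<s\le2$.
It is simple, and it tends to $1$ uniformly as $p\to\infty$.
\item[(b)] For each nonabelian representation $\rho$ with $\rho(m)=e^{\qi s\epsilon}$ and $0<s\le2$,
there is $r>0$ such that
\begin{align}
r^2&=O\bigl(\max(s-1,0)+1/p\bigr),\label{eq:b1}\\
s&=1+O(r+1/p),\label{eq:b2}\\
\rho(\ell)&=1-\kappa r^2\qi+O(r^3+1/p).\label{eq:b3}
\end{align}
\end{enumerate}
Then there is $c_1>0$ such that $u(K)\ge c_1/\epsilon$ whenever $p$ is large enough.
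\end{lemma}

\begin{proof}
Fix a sufficiently small $\zeta>0$, and put $\alpha_0=(1+\zeta)\epsilon$ and $\alpha_1=(1+2\zeta)\epsilon$.
Let $p\ge\zeta^{-3}$ be large. Hypothesis (i) of Theorem~\ref{thm:criterion} holds by (a).

Let $\rho$ be as in hypothesis (ii). Then $\theta\neq0$.
Conjugation by $\qj$ changes the signs of $\theta$ and $\lambda$, so we may apply (b) to $\rho$ or to this
conjugate, with $s=|\theta|/\epsilon\le1+2\zeta$.
By~\eqref{eq:b1} and~\eqref{eq:b3}, $r^2=O(\zeta)$ and $\cos\lambda=1+O(\zeta^{3/2})$.
Thus $\theta=\alpha\cos\lambda$ is positive, no conjugation was needed, and
$s\ge(1+\zeta)\cos\lambda\ge1+\zeta/2$.
By~\eqref{eq:b2}, $r\ge c_2\zeta$ for an absolute constant $c_2>0$. Now~\eqref{eq:b3} gives
$$\sin\lambda=-\kappa r^2+O(r^3+\zeta^3)\le-\kappa r^2/2\le-\kappa c_2^2\zeta^2/2 .$$
So Theorem~\ref{thm:criterion} applies with $\eta=\kappa c_2^2\zeta^2/2$, and gives
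$u(K)\ge\eta\zeta/\bigl(4(1+2\zeta)^2\epsilon\bigr)$.
\end{proof}

We will use the following estimate.
If $\xi_1,\ldots,\xi_n\in\R^3$ and $S=\sum|\xi_k|$ is small, then
\begin{equation}\label{eq:log}
\log(e^{\xi_1}\cdots e^{\xi_n})=\sum\xi_k+O\Bigl(S\sum\operatorname{dist}(\xi_k,\R\qi)\Bigr).
\end{equation}
Indeed, $\log(e^{\xi_1}\cdots e^{\xi_n})-\sum\xi_k$ vanishes when all $\xi_k$ lie in $\R\qi$,
and its derivative in each variable is $O(S)$.

\medskip
We begin with $K_{p,N}$. Put $b=3p$, and divide the strands into three consecutive blocks
$I_1,I_2,I_3$ of size $p$.
Let $\Theta$ be the full twist on all strands, and $\Theta_j$ the full twist on $I_j$. Put
$$W=a_{p+1,1}\,a_{p+2,2}\cdots a_{3p,2p}\quad\mbox{and}\quad\delta=\sigma_{b-1}\cdots\sigma_1,$$
so that $K_{p,N}$ is the closure of $W^{3N}\delta$.

\begin{lemma}\label{lem:word}
We have $W^3=\Theta\,(\Theta_1\Theta_2\Theta_3)^{-3}$.
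Moreover, $K_{p,N}$ is a knot with $g^*=g=3pN$.
\end{lemma}

\begin{proof}
Put $\delta_{k,l}=\sigma_{l-1}\cdots\sigma_k$. Then $a_{p+k,k}=\delta_{k,p+k}\,\delta_{k+1,p+k}^{-1}$.
Moving a braid on the strands $k,\ldots,l-1$ to the right across $\delta_{k,l}$ raises its indices by one.
Moving all the inverse factors of $W$ to the right end, we get
$$W=R\,\delta_{2p+1,3p}^{-2p}=R\,\Theta_3^{-2},\quad\mbox{where }
R=\delta_{1,p+1}\,\delta_{2,p+2}\cdots\delta_{2p,3p}.$$
The braid $R$ is obtained from $\sigma_1\sigma_2\in B_3$ by replacing each strand with $p$ parallel ones.
Hence conjugation by $R$ permutes the $\Theta_j$ cyclically, and $R^3=\Theta(\Theta_1\Theta_2\Theta_3)^{-1}$.
The formula follows.

In particular $W^3$ is pure, so $K_{p,N}$ is a knot.
Its braid is a positive word of length $6pN+b-1$ in band generators.
The associated surface, made of $b$ disks and one band for each letter, has genus $3pN$.
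By Rudolph~\cite{Rud93}, such a surface realizes both $g$ and $g^*$.
\end{proof}

Let $\sigma_k$ act on tuples by $(x_k,x_{k+1})\mapsto(x_kx_{k+1}x_k^{-1},x_k)$. Put
$$P_j=\prod_{k\in I_j}x_k,\qquad P=P_1P_2P_3,\qquad y_j=P^NP_j^{-3N}.$$
By Lemma~\ref{lem:word}, $W^{3N}$ conjugates the entries in $I_j$ by $y_j$.
The braid $\delta$ sends $(x_1,\ldots,x_b)$ to $(Px_bP^{-1},x_1,\ldots,x_{b-1})$.
So the group of $K_{p,N}$ has generators $x_1,\ldots,x_b$ and relations
\begin{equation}\label{eq:rel}
x_{k+1}=y_jx_ky_j^{-1}\quad(k\in I_j,\ k<b),\qquad x_1=Py_3x_by_3^{-1}P^{-1}.
\end{equation}
The last relation follows from the others, since braids preserve $P$.
Multiplying the conjugating elements along the knot and correcting the exponent sum, we find the peripheral pair
\begin{equation}\label{eq:long}
m=x_1,\qquad\ell=x_1^{-b}P\,y_3^p\,y_2^p\,y_1^p .
\end{equation}
For this family we take
$$\epsilon=\frac1{\sqrt3\,p^2N}.$$

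\begin{lemma}\label{lem:alex}
The knots $K_{p,N}$ satisfy condition {\rm(a)} of Lemma~\ref{lem:scale}.
\end{lemma}

\begin{proof}
Let $x_k$ act on $\C$ by $z\mapsto tz+(1-t)w_k$, with $w_1=0$.
The first $b-1$ relations in~\eqref{eq:rel} become linear equations in $w_2,\ldots,w_b$,
whose determinant is $\Delta_K(t)$ up to a unit.
The fixed points of $P_j$ and $P$ are
$$
z_j=\frac{\sum_{k\in I_j}t^kw_k}{\sum_{k\in I_j}t^k}\quad\mbox{and}\quad
z_0=\frac{z_1+t^pz_2+t^{2p}z_3}{1+t^p+t^{2p}} .
$$
Hence $y_j$ is the translation by
\begin{equation}\label{eq:d}
d_j=(t^{3pN}-1)(z_j-z_0),
\end{equation}
and the equations read $w_{k+1}=w_k+d_j$.
Eliminating the $w_k$, we may regard~\eqref{eq:d} as a system in $d_1,d_2,d_3$ with the same determinant. Put
$$
\mu=\frac{\sum_{k=0}^{p-1}kt^k}{\sum_{k=0}^{p-1}t^k},\qquad
f_+=1+(t^{3pN}-1)(p-\mu),\qquad f_-=1-(t^{3pN}-1)\mu .
$$
Then $z_{j+1}-z_j=(p-\mu)d_j+\mu d_{j+1}$ for $j=1,2$.
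Row operations with determinant $1+t^p+t^{2p}$ turn~\eqref{eq:d} into
$$f_-d_2=f_+d_1,\qquad f_-d_3=f_+d_2,\qquad d_1+t^pd_2+t^{2p}d_3=0 .$$
Therefore, up to a unit,
$$\Delta_K(t)=\frac{f_-^2+t^pf_+f_-+t^{2p}f_+^2}{1+t^p+t^{2p}} .$$

Let $t=e^{2\qi s\epsilon}$, where $s$ is complex and $|s|\le3$.
Then $t^p=1+O(1/p)$, $\mu=p/2+O(1)$ and $t^{3pN}-1=2\sqrt3\,\qi s/p+O(1/p^2)$.
So $f_\pm=1\pm\sqrt3\,\qi s+O(1/p)$, and the fraction above equals $1-s^2+O(1/p)$.
By Rouch\'e's theorem, for large $p$ it has exactly two zeros in the disk.
They are simple and tend to $\pm1$.
They are real, because the roots of $\Delta_K$ are invariant under $t\mapsto1/\bar t$.
\end{proof}

\begin{lemma}\label{lem:triangle}
The knots $K_{p,N}$ satisfy condition {\rm(b)} of Lemma~\ref{lem:scale}, with $\kappa=1/(2\sqrt3)$.
\end{lemma}

\begin{proof}
We omit $\rho$ from the notation.
Write $x_k=\exp(s\epsilon v_k)$, where the $v_k$ are unit vectors and $v_1=\qi$.
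Let $\bar v_j$ be the mean of the $v_k$ over $I_j$, and let $\bar v$ be their mean over all $k$. Put
$$Y_j=\sqrt3\,s\,(\bar v-\bar v_j),\qquad r^2=|Y_1|^2+|Y_2|^2+|Y_3|^2 .$$
Then $Y_1+Y_2+Y_3=0$ and $r=O(1)$.
We read $k$ modulo $b$ and $j$ modulo $3$.

Let $d=\max|v_k-\qi|$. It is positive, since $\rho$ is nonabelian.
The element $y_j$ is a product of $6pN$ factors $x_k^{\pm1}$, and $6pNs\epsilon=O(1/p)$.
So~\eqref{eq:log} gives $\log y_j=Y_j/p+O(d/p^2)$.
Adding up the steps $|v_{k+1}-v_k|$ given by~\eqref{eq:rel}, we get $d=O(r+d/p)$.
Hence $d=O(r)$, and in particular $r>0$. We also have $|P-x_1^b|\le bs\epsilon d$. Thus
\begin{equation}\label{eq:y}
v_k=\qi+O(r),\qquad\log y_j=Y_j/p+O(r/p^2),\qquad P=x_1^b+O(r/p).
\end{equation}
By~\eqref{eq:rel}, for $k\in I_j$,
\begin{equation}\label{eq:step}
v_{k+1}-v_k=\frac2p\,Y_j\times v_k+e_k,\qquad\mbox{where }\sum_{k=1}^b|e_k|=O(r/p).
\end{equation}
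Here $e_k=O(r/p^2)$ for $k<b$, and $e_b=O(r/p)$ because $x_1^b$ commutes with $v_1$.

\medskip\noindent\emph{Proof of~\eqref{eq:b1}.}\ \
Define points $Z_k\in\R^3$ by $Z_k-Z_{k-1}=Y_j/p$ for $k\in I_j$, and $Z_p+Z_{2p}+Z_{3p}=0$.
They run around a triangle with sides $Y_1,Y_2,Y_3$ and centroid $0$.
Hence $Z_k=O(r)$, and $Z_k\times Y_j=\frac13Y_1\times Y_2$ for $k\in I_j$.
Summation by parts and~\eqref{eq:step} give
\begin{align}
r^2&=-\sqrt3\,s\sum_k\langle Z_k-Z_{k-1},v_k\rangle
=\sqrt3\,s\sum_k\langle Z_k,v_{k+1}-v_k\rangle\notag\\
&=2\sqrt3\,s\,\langle Y_1\times Y_2,\bar v\rangle+O(r^2/p).\label{eq:area}
\end{align}
Weitzenb\"ock's inequality says that the sum of the squares of the sides of a triangle is at least
$4\sqrt3$ times its area. That is, $r^2\ge2\sqrt3\,|Y_1\times Y_2|$.
So~\eqref{eq:area} implies $s|\bar v|\ge1-O(1/p)$. Consequently
$$r^2=3s^2\Bigl(\sum_j|\bar v_j|^2-3|\bar v|^2\Bigr)\le9s^2(1-|\bar v|^2)\le9(s^2-1)+O(1/p).$$

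\medskip\noindent\emph{Proof of~\eqref{eq:b2}.}\ \
The difference $\bar v_{j+1}-\bar v_j$ is the mean of $v_{k+p}-v_k$ over $k\in I_j$.
By~\eqref{eq:y} and~\eqref{eq:step}, it equals $(Y_j+Y_{j+1})\times\qi+O(r^2+r/p)$. Hence
$$Y_j-Y_{j+1}=-\sqrt3\,s\,Y_{j+2}\times\qi+O(r^2+r/p).$$
We have $\sum|Y_j-Y_{j+1}|^2=3r^2$.
Also $\langle Y_j,\qi\rangle=O(r^2)$, because $\langle v_k,\qi\rangle=1+O(r^2)$.
Taking the Euclidean norm of the three equations together, we get
$\sqrt3\,r=\sqrt3\,sr+O(r^2+r/p)$. Now divide by $r$.

\medskip\noindent\emph{Proof of~\eqref{eq:b3}.}\ \
By~\eqref{eq:long}, \eqref{eq:y} and the equality $Y_1+Y_2+Y_3=0$,
$$\ell=e^{Y_3}e^{Y_2}e^{Y_1}+O(1/p)=1-Y_1\times Y_2+O(r^3+1/p).$$
Since $\ell$ commutes with $m$, it lies in $\C$.
By~\eqref{eq:area} and~\eqref{eq:b2}, the $\qi$ component of $Y_1\times Y_2$ is
$r^2/(2\sqrt3)+O(r^3+1/p)$.
\end{proof}

Next we construct $L_p$.
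A diagram is \emph{rectangular} if it consists of horizontal and vertical segments,
and the vertical segment is on top at each crossing.
The braid index of a knot is at most the number of segments in such a diagram~\cite{Cro95}.

Draw the torus knot $T=T(p,p+1)$ as the closure of $(\sigma_1\cdots\sigma_{p-1})^{p+1}$,
with each factor $\sigma_1\cdots\sigma_{p-1}$ drawn as one vertical segment over $p-1$ horizontal ones.
This is a rectangular diagram with $O(p)$ segments and writhe
$$n=p^2-1 .$$
Place this diagram and a copy rotated by $\pi$ so that they overlap only near one outer corner of each.
They then meet in two points. Make one of these a 4-valent vertex, and the other a crossing with the vertical segment on top.
Thickening this graph with the blackboard framing, we get a once-punctured torus made of two bands.
Let $L_p$ be its boundary.

The knot $L_p$ has a rectangular diagram with $O(p)$ segments, so $b(L_p)=O(p)$.
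The surface has Seifert matrix $\left(\begin{smallmatrix}n&1\\0&n\end{smallmatrix}\right)$. Hence
\begin{equation}\label{eq:alexL}
\Delta_{L_p}(e^{2\qi\theta})=1-4n^2\sin^2\theta ,
\end{equation}
and $g(L_p)=1$.

\begin{proposition}\label{prop:L}
The knots $L_p$ satisfy the conditions of Lemma~\ref{lem:scale}, with $\epsilon=1/(2n)$ and $\kappa=1$.
\end{proposition}

\begin{proof}
Condition (a) is immediate from~\eqref{eq:alexL}.
Let $\rho$ be as in (b), and put $\theta=s\epsilon\le1/n$.

Let $J$ be the boundary of the plumbing of two unknotted annuli, each with framing $n$.
The knot $L_p$ is obtained from $J$ by tying $T$ into each band, preserving the framings.
We first show that $\rho$ comes from a representation of the group of $J$.

Define the \emph{angle} of an element of $\SU(2)$ to be its distance from $1$.
The group of $T$ is $\langle a_1,a_2\mid a_1^p=a_2^{p+1}\rangle$, with meridian $a_1a_2^{-1}$.
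In a nonabelian representation, the central element $a_1^p=a_2^{p+1}$ maps to $\pm1$, while $a_1$ and $a_2$ do not.
So their angles lie in $(0,\pi)$ and are multiples of $\pi/p$ and $\pi/(p+1)$, respectively.
By the triangle inequality, the meridian has angle at least $\pi/(p(p+1))$.

In the exterior of $L_p$, the meridian of each copy of $T$ is a loop around a band.
It is a product of a conjugate of $m$ and a conjugate of $m^{-1}$.
Its angle under $\rho$ is therefore at most $2/n$, which is less than $\pi/(p(p+1))$ for $p\ge3$.
Hence $\rho$ is abelian on the exteriors of both copies of $T$, and kills their longitudes.
It follows that $\rho$ descends to the group of $J$, with the same values on $m$ and $\ell$.

Let $x$ and $y$ be loops around the two bands of $J$.
Cutting along the Seifert surface gives the standard presentation (see~\cite{Lin01} for the method)
$$\langle m,x,y\mid mx^nym^{-1}=x^n,\ my^nm^{-1}=y^nx\rangle,\qquad\ell=x^ny^nx^{-n}y^{-n}.$$
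Omitting $\rho$, put $v=y^{-n}\qi y^n$ and $w=x^{-n}\qi x^n$.
The relations become $x=e^{\theta v}e^{-\theta\qi}$ and $y=e^{-\theta w}e^{\theta\qi}$. Put
$$X=\tfrac s2(v-\qi),\qquad Y=\tfrac s2(\qi-w),\qquad r^2=|X|^2+|Y|^2 .$$
Then $|X|,|Y|\le2$, and $r>0$ since $\rho$ is nonabelian.
By~\eqref{eq:log}, $x^n=e^X+O(r/n)$ and $y^n=e^Y+O(r/n)$. Therefore
\begin{equation}\label{eq:XY}
X=\tfrac s2\bigl(e^{-Y}\qi e^Y-\qi\bigr)+O(r/n),\qquad
Y=\tfrac s2\bigl(\qi-e^{-X}\qi e^X\bigr)+O(r/n).
\end{equation}

Conjugation by $e^Y$ moves a unit vector by at most $2\sin|Y|$, and likewise for $X$.
Since $\sin^2\tau\le\tau^2-\tau^4/8$ for $0\le\tau\le2$, we obtain from~\eqref{eq:XY}
$$r^2\le s^2\bigl(r^2-r^4/16\bigr)+O(r^2/n).$$
Thus $s^2r^2/16\le s^2-1+O(1/n)$. This gives $s\ge1/2$ for large $p$, and then~\eqref{eq:b1}.

Expanding~\eqref{eq:XY} to first order, we have
$$X=s\,\qi\times Y+O(r^2+r/n),\qquad Y=-s\,\qi\times X+O(r^2+r/n).$$
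So $X$ and $Y$ are orthogonal to $\qi$ up to the same error, and taking norms gives
$r=sr+O(r^2+r/n)$. This is~\eqref{eq:b2}.

Finally, $\ell=1+2X\times Y+O(r^3+1/n)$ lies in $\C$, and
$$2\langle X\times Y,\qi\rangle=\langle Y,\qi\times X\rangle-\langle X,\qi\times Y\rangle
=-r^2+O(r^3+1/p).$$
This is~\eqref{eq:b3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:families}]
The statements on genus and braid index were proved above.
For all sufficiently large $p$, the bounds on the unknotting number follow from Lemma~\ref{lem:scale},
together with Lemmas~\ref{lem:alex} and~\ref{lem:triangle} and Proposition~\ref{prop:L}.
For the finitely many remaining $p$, we use $u(K_{p,N})\ge g^*(K_{p,N})=3pN$ and $u(L_p)\ge1$,
and decrease $c_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:ratio}]
The upper bounds follow from Ito's inequality, as explained in the introduction.
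It remains to prove the lower bound in Theorem~\ref{thm:main}, which implies the one in the corollary.
Let $c_0$ and $C$ be as in Theorem~\ref{thm:families}.

\case{1}{$b<2C$}
The torus knot $T(2,2g+1)$ has unknotting number $g$, and $b(g+b)\le2b^2g\le8C^2g$.

\case{2}{$b\ge2C$ and $g\ge b$}
Let $p=\lfloor b/3\rfloor$ and $N=\lfloor g/3p\rfloor$. Then $p\ge b/6$ and $N\ge g/6p$, so
$$U(g,b)\ge u(K_{p,N})\ge c_0\,p^2N\ge c_0\,bg/36\ge c_0\,b(g+b)/72 .$$

\case{3}{$b\ge2C$ and $g<b$}
Let $p=\lfloor b/C\rfloor$. Then $p\ge b/2C$, so
$U(g,b)\ge u(L_p)\ge c_0\,b^2/4C^2\ge c_0\,b(g+b)/8C^2$.
\end{proof}

\begin{thebibliography}{MMMM}

\bibitem[Ban22]{Ban22}
I.~Banfield,
\emph{Almost all strongly quasipositive braid closures are fibered},
J.\ Knot Theory Ramifications \textbf{31} (2022).

\bibitem[BKL98]{BKL98}
J.S.~Birman, K.H.~Ko and S.J.~Lee,
\emph{A new approach to the word and conjugacy problems in the braid groups},
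Adv.\ Math.\ \textbf{139} (1998) 322--353.

\bibitem[BT26]{BT26}
B.~Bode and P.~Tru\"ol,
\emph{On $\mathcal T$-positive links},
arXiv:2605.10502.

\bibitem[BD95]{BD95}
P.J.~Braam and S.K.~Donaldson,
\emph{Floer's work on instanton homology, knots and surgery},
The Floer Memorial Volume, Progr.\ Math.\ \textbf{133} (1995) 195--256.

\bibitem[BH25]{BH25}
M.~Brittenham and S.~Hermiller,
\emph{Unknotting number is not additive under connected sum},
arXiv:2506.24088.

\bibitem[Cro95]{Cro95}
P.R.~Cromwell,
\emph{Embedding knots and links in an open book I: Basic properties},
Topology Appl.\ \textbf{64} (1995) 37--58.

\bibitem[Dae20]{Dae20}
A.~Daemi,
\emph{Chern--Simons functional and the homology cobordism group},
Duke Math.\ J.\ \textbf{169} (2020) 2827--2886.

\bibitem[DS24]{DS24}
A.~Daemi and C.~Scaduto,
\emph{Chern--Simons functional, singular instantons, and the four-dimensional clasp number},
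J.\ Eur.\ Math.\ Soc.\ \textbf{26} (2024); arXiv:2007.13160.

\bibitem[Don02]{Don02}
S.K.~Donaldson,
\emph{Floer homology groups in Yang--Mills theory},
Cambridge Tracts in Math.\ \textbf{147}, 2002.

\bibitem[FP22]{FP22}
P.~Feller and J.~Park,
\emph{A note on the four-dimensional clasp number of knots},
Math.\ Proc.\ Cambridge Philos.\ Soc.\ \textbf{173} (2022); arXiv:2009.01815.

\bibitem[FH91]{FH91}
M.H.~Freedman and Z.-X.~He,
\emph{Divergence-free fields: energy and asymptotic crossing number},
Ann.\ of Math.\ \textbf{134} (1991) 189--229.

\bibitem[Her94]{Her94}
C.M.~Herald,
\emph{Legendrian cobordism and Chern--Simons theory on 3-manifolds with boundary},
Comm.\ Anal.\ Geom.\ \textbf{2} (1994) 337--413.

\bibitem[Her97]{Her97}
C.M.~Herald,
\emph{Flat connections, the Alexander invariant, and Casson's invariant},
Comm.\ Anal.\ Geom.\ \textbf{5} (1997) 93--120.

\bibitem[HK18]{HK18}
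C.M.~Herald and P.~Kirk,
\emph{Holonomy perturbations in a cylinder, and regularity for traceless $SU(2)$ character varieties of tangles},
Quantum Topol.\ \textbf{9} (2018).

\bibitem[IPT26]{IPT26}
H.~Imori, J.~Park and M.~Taniguchi,
\emph{Unknotting number, ribbon concordance, and singular instantons},
arXiv:2607.12768.

\bibitem[Ito22]{Ito22}
T.~Ito,
\emph{A quantitative Birman--Menasco finiteness theorem and its application to crossing number},
J.\ Topol.\ \textbf{15} (2022); arXiv:2010.12150.

\bibitem[Ito24]{Ito24}
T.~Ito,
\emph{Genus non-increasing totally positive unknotting number},
arXiv:2406.14918.

\bibitem[KM04]{KM04}
P.B.~Kronheimer and T.S.~Mrowka,
\emph{Dehn surgery, the fundamental group and $SU(2)$},
Math.\ Res.\ Lett.\ \textbf{11} (2004) 741--754.

\bibitem[KM10]{KM10}
P.B.~Kronheimer and T.S.~Mrowka,
\emph{Knots, sutures, and excision},
J.\ Differential Geom.\ \textbf{84} (2010) 301--364.

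\bibitem[KM11]{KM11}
P.B.~Kronheimer and T.S.~Mrowka,
\emph{Knot homology groups from instantons},
J.\ Topol.\ \textbf{4} (2011) 835--918.

\bibitem[LL13]{LL13}
E.-K.~Lee and S.-J.~Lee,
\emph{Unknotting number and genus of 3-braid knots},
J.\ Knot Theory Ramifications \textbf{22} (2013); arXiv:1305.3455.

\bibitem[LPZ23]{LPZ23}
T.~Lidman, J.~Pinz\'on-Caicedo and R.~Zentner,
\emph{Toroidal homology spheres and $SU(2)$-representations},
J.\ Topol.\ \textbf{16} (2023); arXiv:2101.02621.

\bibitem[Lin01]{Lin01}
X.-S.~Lin,
\emph{Representations of knot groups and twisted Alexander polynomials},
Acta Math.\ Sin.\ \textbf{17} (2001) 361--380.

\bibitem[Owe08]{Owe08}
B.~Owens,
\emph{Unknotting information from Heegaard Floer homology},
Adv.\ Math.\ \textbf{217} (2008) 2353--2376.

\bibitem[Rud93]{Rud93}
L.~Rudolph,
\emph{Quasipositivity as an obstruction to sliceness},
Bull.\ AMS \textbf{29} (1993) 51--59.

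\bibitem[Sch00]{Sch00}
M.~Schwarz,
\emph{On the action spectrum for closed symplectically aspherical manifolds},
Pacific J.\ Math.\ \textbf{193} (2000) 419--461.

\bibitem[Vit92]{Vit92}
C.~Viterbo,
\emph{Symplectic topology as the geometry of generating functions},
Math.\ Ann.\ \textbf{292} (1992) 685--710.

\bibitem[Zen18]{Zen18}
R.~Zentner,
\emph{Integer homology 3-spheres admit irreducible representations in $SL(2,\mathbb C)$},
Duke Math.\ J.\ \textbf{167} (2018) 1643--1712.

\end{thebibliography}
\end{document}
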